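\documentclass[11pt,a4paper,oneside,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\F{\mathcal{F}}
\def\V{\mathcal{V}}
\def\M{\widetilde{M}}
\def\Isom{\operatorname{Isom}}
\def\SL{\operatorname{SL}}
\def\SO{\operatorname{SO}}
\def\vol{\operatorname{vol}}
\def\grad{\operatorname{grad}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{pr}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{notation}[theorem]{Notation}

\title[Completeness with several Lorentz factors]{Completeness of compact locally symmetric manifolds with several Lorentz factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

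\begin{abstract}
We prove that a compact locally symmetric pseudo-Riemannian manifold, of arbitrary signature, is geodesically complete if each of its de Rham--Wu factors is Riemannian or Lorentz of constant curvature. Cahen--Wallach factors are also allowed when the flat factor is definite. Nothing is assumed about the holonomy group or the developing map. In particular, compact manifolds locally isometric to a product of any number of anti de Sitter spaces, such as the group $\SL(2,\R)^\ell$, are complete. We also show that no compact locally symmetric manifold of this kind has a de Sitter factor.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Is a compact locally symmetric pseudo-Riemannian manifold geodesically complete? Equivalently, is it a quotient of its simply connected symmetric model? A positive answer was suggested by Tholozan \cite{Th}. In Lorentz signature the problem is solved. Carri\`ere \cite{Ca} treated flat manifolds and Klingler \cite{Kl} manifolds of constant curvature. Cahen--Wallach factors are dealt with in \cite{LS,MZ,LM}, and Allout and Hanounah \cite{AH} settled the cases that were left.

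Much less is available in higher signature, where the main results concern \emph{Kleinian} manifolds, that is, quotients of an open subset of the model. Under this assumption, completeness was proved by Tholozan \cite{Th} for semisimple groups of rank one and for two complex flat geometries. Diaf, Galiay and Hanounah proved it in the flat case of signature $(2,2)$ \cite{DGH1}, and for unimodular affine manifolds with solvable holonomy or rank one linear holonomy \cite{DGH2}. See also \cite{Ha} for certain solvable symmetric spaces.

We prove completeness for a class of symmetric spaces in which all signatures occur, with no Kleinian assumption.

\begin{theorem}\label{main}
Let $M$ be a compact locally symmetric pseudo-Riemannian manifold with simply connected model $X$. Assume that every factor in the de Rham--Wu decomposition of $X$, including the maximal flat one, is Riemannian or Lorentz up to the sign of its metric. If $X$ has a Cahen--Wallach factor, assume moreover that the maximal flat factor is definite. Then $M$ is geodesically complete.
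\end{theorem}

Every Lorentz symmetric space satisfies these assumptions, so the main theorem of \cite{AH} is the case of a single Lorentz factor. Since $\SL(2,\R)$ is locally an anti de Sitter space, we also obtain the following statement. To our knowledge it is the first of its kind for semisimple groups of higher rank.

\begin{cor}
For every $\ell\geq1$, a compact manifold locally isometric to $\SL(2,\R)^\ell$ with a bi-invariant metric is geodesically complete. In particular this holds for $\SO(2,2)$ with its Killing metric.
\end{cor}

\subsection{De Sitter factors}
The Calabi--Markus phenomenon \cite{CM} was extended in \cite{AH} to products of a de Sitter space with a Riemannian symmetric space. It persists in the presence of other Lorentz factors.

\begin{pr}\label{desitter}
In the situation of Theorem \ref{main}, no factor of $X$ is, up to sign, the universal cover of a de Sitter space.
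\end{pr}

\subsection{The method}
The proofs of Carri\`ere and Klingler rest on the fact that a Lorentz transformation contracts at most one direction, which forces the universal cover to be convex. With $\ell$ Lorentz factors, $\ell$ directions can be contracted. One must then exclude, for instance, that the universal cover of $M$ is a covering of the complement of a product $H_1\times H_2$ of lightlike hyperplanes in $X_1\times X_2$, or that it is branched along infinitely many such products.

We use convexity only along the leaves tangent to a single factor. We then show, by induction on the number of factors, that almost every leaf tangent to several factors is a product. If this fails, the singularities cut the anti de Sitter leaves into \emph{cells}. To a cell we attach equivariantly a random quadratic form, whose logarithmic gradient expands volume near the conformal boundary. As $M$ has finite volume, almost no cell can contain a neighbourhood of a boundary point. This principle is used twice: first to obtain bounds in the transverse directions, and then, with these bounds, to reach a contradiction. For a single lightlike hyperplane, such divergence arguments appear in \cite{Kl,Fr,AH}.

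\subsection{Other factors}
Our method needs convexity along each factor. It therefore says nothing about a factor of signature $(p,q)$ with $p,q\geq2$; in particular, we do not settle the flat case of signature $(2,2)$ raised in \cite{AH}. The product of a Cahen--Wallach space and a Minkowski space is left out because its isometry group does not preserve the Minkowski directions.

\section{Symmetric spaces}

A simply connected pseudo-Riemannian symmetric space is the product of a maximal flat factor and of indecomposable non-flat symmetric spaces \cite{Wu}. This is its de Rham--Wu decomposition.

\begin{fact}[\cite{CW}]
A simply connected, indecomposable, non-flat Lorentz symmetric space has constant curvature or is a Cahen--Wallach space. The latter is $\R^{d+2}$ with the metric $2du\,dv+\langle Sw,w\rangle du^2+|dw|^2$, where $S$ is symmetric and invertible.
\end{fact}

Let $X$ be as in Theorem \ref{main}. We write
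\[X=X_1\times\dots\times X_\ell\times Y,\]
where the $X_i$ are the factors of dimension at least $2$ which are, up to sign, Lorentz of constant curvature. At most one of them is flat. The space $Y$ is the product of the definite factors and of the Cahen--Wallach factors.

\subsection{The isometry group}

\begin{pr}\label{split}
The group $\Isom(X)$ has finitely many components, and its identity component is $G=\Isom^o(X_1)\times\dots\times\Isom^o(X_\ell)\times \Isom^o(Y)$. There are $G$-equivariant fibrations $Y=Y_0\to Y_1\to Y_2\to Y_3=\{\mathrm{pt}\}$ with simply connected fibers, each carrying a $G$-invariant Riemannian metric along its fibers.
\end{pr}

\begin{proof}
The isotropy group in $\Isom(X)$ is the group of isometries of the tangent space $T$ that preserve the curvature tensor $R$. It is algebraic, which gives the first assertion. The isotropy group $G_o$ in $G$ is connected and normalizes the holonomy algebra $\mathfrak h$.

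The non-trivial irreducible $\mathfrak h$-submodules of $T$ are the tangent spaces of the factors that are neither flat nor Cahen--Wallach, except that a Lorentz surface contributes its two lightlike lines. They are finite in number, so $G_o$ preserves each of them. It also preserves the orthogonal $T'$ of their sum. By our assumption, $T'$ is either the tangent space of the flat $X_i$ or is tangent to $Y$. Hence $G$ splits as stated.

If there is no Cahen--Wallach factor, then $Y$ has an invariant Riemannian metric and we are done. Otherwise, index these factors by $a$. The subspace $V=\mathfrak h\mathfrak hT'$ is spanned by the $\partial_{v_a}$, and it is $G_o$-invariant, as is its orthogonal $V^\perp$ in $T'$. For $u=(u_a)\in T'/V^\perp$, the operator $R(\cdot,u)u$ on $V^\perp/V$ is the sum of the $\pm u_a^2S_a$. So $G_o$ preserves the quartic form $\sum u_a^4\operatorname{tr}S_a^2$, whose symmetry group is finite. Therefore $G_o$ acts trivially on $T'/V^\perp$ and on its dual $V$. In $V^\perp/V$ it preserves the image of each $S_a$ and their common kernel, and all these subspaces are definite. The fibrations are obtained by forgetting first the $v_a$, then the $w_a$ and the flat factor, and finally everything else.
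\end{proof}

\begin{notation}
Passing to a finite cover, we assume that $M$ is a connected $(G,X)$-manifold. We change the sign of the metric of $X_i$, if necessary, to make it Lorentz. Put $\Gamma=\pi_1(M)$, and let $D=(D_1,\dots,D_\ell,D_Y):\M\to X$ be the developing map. Since $X$ is geodesically complete, our task is to show that $D$ is bijective.
\end{notation}

\section{The developing map along the leaves}

\subsection{The foliations}
For $I\subset\{1,\dots,\ell\}$, put $X_I=\prod_{i\in I}X_i$. Let $\F_I$ be the corresponding foliation of $\M$ and $L_I(p)$ its leaf through $p$. We write $\F_i$ and $L_i(p)$ when $I=\{i\}$, and we put
\[\Omega_i(p)=D_i(L_i(p))\subset X_i.\]
The foliation $\F_Y$ is defined likewise. We fix a $\Gamma$-invariant Riemannian metric on $\M$. All leaves are complete for the induced metric. By a \emph{lift} we always mean a continuous local section of $D$.

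The parallel volume of $\M$ is locally the product of the volume of the leaves and a holonomy-invariant transverse measure. Fubini's theorem gives two facts, which remain true if one adds measurable parameters that are constant along the leaves.
\begin{itemize}
\item[(V1)] A null set meets the leaf of almost every point in a set of leafwise volume zero.
\item[(V2)] An equivariant Borel injection which preserves each leaf, and is piecewise smooth along the leaves with Jacobian at least $c$, multiplies measures in $M$ by at least $c$.
\end{itemize}

\begin{lemma}\label{Yleaves}
The map $D_Y$ sends each leaf of $\F_Y$ bijectively onto $Y$. Hence $\M$ is the product of $Y$ with any leaf of $\F_{\{1,\dots,\ell\}}$.
\end{lemma}

\begin{proof}
Let $\mathcal G_a$ be the foliation of $\M$ defined by the fibers of $Y\to Y_a$. We show by induction that its leaves develop bijectively onto these fibers. A leaf of $\mathcal G_a$ submerses to a fiber $F$ of $Y_{a-1}\to Y_a$. Since the metric of $F$ is invariant and $M$ is compact, a path in $F$ and its lift orthogonal to $\mathcal G_{a-1}$ have comparable lengths. So such lifts exist for all time, and the submersion is a fiber bundle. Its fibers are connected because $F$ is simply connected. They are thus leaves of $\mathcal G_{a-1}$, and the induction hypothesis applies. The last assertion follows by transporting the fibers of $D_Y$ along $\F_Y$.
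\end{proof}

\subsection{Injectivity on Lorentz leaves}
A \emph{hyperplane} of $X_i$ will always mean a complete, connected, totally geodesic \emph{lightlike} hypersurface. It separates $X_i$ into two \emph{half-spaces}.

\begin{pr}\label{leaves}
Assume that $X_i$ is flat or has dimension at least $3$. Then $D_i$ is injective on every leaf of $\F_i$. The image $\Omega_i(p)$ is $X_i$, a half-space, or the region between two disjoint hyperplanes.
\end{pr}

The argument is that of Carri\`ere and Klingler, and it was adapted to products with a Riemannian factor in \cite{Ze,Fr,AH}. We give it in full because our other factors are not Riemannian. Note that leaves of general Lorentz foliations can be incomplete \cite{HM,AH}.

\begin{proof}
Let $L$ be a leaf. Fix $o\in X_i$ and a projective chart centered at $o$, in which geodesics are lines and the isotropy group acts linearly. Let $B$ be a small round ball in this chart. By compactness of $M$, each $p\in L$ has a neighbourhood $B_p\subset L$, of uniformly bounded diameter, which $D_i$ maps bijectively onto $g_pB$ for an isometry $g_p$ with $g_po=D_i(p)$. If $p_n$ leaves every compact subset of $L$, so does $B_{p_n}$. The Cartan decomposition of the Lorentz group gives:
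\begin{itemize}
\item[$(*)$] if $D_i(p_n)$ converges, there is $\delta>0$ such that each $g_{p_n}B$ contains the $\delta$-neighbourhood of $D_i(p_n)$ in some hyperplane.
\end{itemize}
Let $O\subset X_i$ be a small convex open set in a projective chart, and $L'$ a component of its preimage in $L$. Each $g_pB\cap O$ is convex.

\emph{The component $L'$ is convex.} Suppose that two sides of a non-degenerate triangle in $O$ lift from a point $p\in L'$ over their common vertex. The set $\mathcal S\subset O$ of endpoints of segments that lift from $p$ is open, and it has a lift $s$. Let $\alpha,\beta,\gamma$ be barycentric coordinates on the triangle, with $\gamma=1$ at $D_i(p)$, and let $R_c=\{\alpha\beta<c\gamma^2\}$. For small $c>0$ we have $R_c\subset\mathcal S$.

Assume that $R_c\subset \mathcal S$ and that a point $x$ of the arc $\alpha\beta=c\gamma^2$ is not in $\mathcal S$. Let $x_n\in R_c$ tend to $x$ radially. Then $p_n=s(x_n)$ leaves every compact set. By $(*)$, the set $g_{p_n}B$ contains a segment of fixed small length in the triangle, centered at $x_n$. The complement of $R_c$ is convex, so one half of this segment lies in $R_c$. The arc is strictly convex, so the far endpoints of these halves subconverge to a point of $R_c$. Their images under $s$ lie in $B_{p_n}$ and converge, a contradiction.

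Thus $\overline{R_c}\subset\mathcal S$, and it follows that $R_c\subset \mathcal S$ for all $c$. After slightly prolonging the two sides, we see that the closed triangle lifts. Being joined by a segment is therefore an equivalence relation on $L'$ with open classes. So $D_i$ maps $L'$ bijectively onto a convex set $C$.

\emph{The boundary.} Let $x\in O\cap\partial C$, and take $p_n\in L'$ with $D_i(p_n)\to x$. Since $g_{p_n}B\cap O\subset C$, property $(*)$ shows that $\overline C$ contains a neighbourhood of $x$ in a hyperplane $H$. By convexity, $\partial C$ coincides with $H$ near $x$. Hence every component of $O\cap\partial C$ has the form $O\cap H$. Adding these faces turns $L$ into a manifold $\overline L$ whose boundary components cover hyperplanes.

These coverings are trivial. Indeed, hyperplanes are simply connected except in the $3$-dimensional de Sitter space. There, the fundamental group of a hyperplane is generated by its intersection with a totally geodesic spacelike sphere. The preimage of this sphere in $\overline L$ is a complete spherical surface with geodesic boundary. Its components with boundary are hemispheres, so the generator lifts to closed curves.

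Now glue to each boundary component of $\overline L$ the half-space lying on the other side. The resulting manifold evenly covers each $O$, so it is $X_i$. Thus $L$ embeds as a region bounded by disjoint hyperplanes. Disjoint hyperplanes are totally ordered by time in the flat and anti de Sitter cases, while any two hyperplanes of de Sitter space meet. So there are at most two of them.
\end{proof}

Following a path in a leaf through foliation charts gives the next statement. It is our tool for extending lifts in the direction of one factor.

\begin{cor}\label{transport}
Let $s:K\to\M$ be continuous. The set $\{(x,k):x\in\Omega_i(s(k))\}$ is open in $X_i\times K$, and the point of $L_i(s(k))$ over $x$ depends continuously on $(x,k)$.
\end{cor}

\section{The case of a de Sitter factor}

\begin{proof}[Proof of Proposition \ref{desitter}]
Suppose first that some $X_i$ is a surface of non-zero curvature. A lightlike direction of $X_i$ defines an oriented parallel line bundle on $M$. Its curvature is an exact form, and it is a non-zero constant multiple of $D_i^*\vol_{X_i}$. The volume form of $M$ is then exact, which is impossible.

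Now let $X_i$ be a de Sitter space of dimension at least $3$. As in \cite{CM,AH}, we use that any two totally geodesic spacelike hyperspheres meet. Let $S$ be one of them. Suppose that $\Omega_i(p)=X_i$ for some $p$. Then $S\times B$ lifts, for a small compact ball $B$ in the product of the other factors. No half-space contains $S$, so this lift extends to $X_i\times B$. If $\gamma\in\Gamma$ maps a point of the lifted $X_i\times B$ to another such point, then the lifted $S\times B$ meets its $\gamma$-translate. This happens for only finitely many $\gamma$. So $X_i\times B$ maps to $M$ with bounded multiplicity, although its volume is infinite.

Hence every $\Omega_i(p)$ is a half-space. Up to scale, its metric is $-dt^2+e^{2t}|dy|^2$, and the vector field $\partial_t$ is canonical. Its time-one map is an equivariant Borel bijection of $\M$ with constant leafwise Jacobian greater than $1$. This contradicts (V2).
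\end{proof}

From now on, each $X_i$ is the universal cover of an anti de Sitter space of dimension at least $3$, except possibly for one Minkowski space, which we call $X_m$. All the domains $\Omega_i(p)$ are then \emph{causally convex}: they contain every causal curve whose endpoints they contain.

\section{Cells in anti de Sitter leaves}

\subsection{The conformal model}
Up to scale, an anti de Sitter factor $X_i$ of dimension $n$ is the product of $\R$ and an open hemisphere of $\mathbb S^{n-1}$, with the metric $\rho^{-2}(-dt^2+d\theta^2)$. Here $\theta=(\theta',\rho)$ and $\rho>0$ is the height. The map $(t,\theta)\mapsto\rho^{-1}(\cos t,\sin t,\theta')$ is the covering onto the quadric $\langle x,x\rangle=-1$ in $\R^{2,n-1}$. Allowing $\rho=0$ gives $\overline X_i=X_i\cup\partial X_i$. A point $\xi=(\tau,u)\in\partial X_i$ defines the null vector $\hat\xi=(\cos\tau,\sin\tau,u)$, and
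\begin{equation}\label{pairing}
\langle\hat\xi,\hat\xi'\rangle=\cos d(u,u')-\cos(\tau-\tau'),
\end{equation}
where $d$ is the spherical distance. The hyperplanes are the graphs
\[H(\xi)=\{t=f_\xi(\theta)\},\qquad f_\xi(\theta)=\tau+d(\theta,u).\]
We write $\xi\leq\xi'$ if $f_\xi\leq f_{\xi'}$, that is, if $\tau'-\tau\geq d(u,u')$.

The isometry $z(t,\theta',\rho)=(t+\pi,-\theta',\rho)$ commutes with $\Isom^o(X_i)$. All timelike geodesics through a point $q$ pass through the points $z^rq$, $r\in\Z$, and they fill the open diamonds between consecutive ones. The diamond between $z^{-N}q$ and $z^Nq$ contains the slab $|t-t(q)|\leq(N-1)\pi$.

\begin{defi}
An open subset of $X_i$ is \emph{thick} if it contains the intersection of $X_i$ with a neighbourhood of some point of $\partial X_i$.
\end{defi}

Every $\Omega_i(p)$ is thick, because $f_\xi$ and $f_{\xi'}$ differ somewhere on the equator when $\xi\ne\xi'$.

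\begin{lemma}\label{nullline}
Let $U$ be a component of an open set which is an intersection of half-spaces of $X_i$. If $U$ contains a complete lightlike geodesic, then $U$ is thick.
\end{lemma}

\begin{proof}
The geodesic joins a point $b=(\tau_b,u_b)\in\partial X_i$ to $zb$ inside $H(b)$. If it lies above $H(\xi)$, then evaluation at $b$ gives $\xi\leq b$. If it lies below $H(\xi)$, then evaluation at $zb$ gives $b\leq\xi$, and hence $f_\xi-f_b\leq2(\tau-\tau_b)$. As $U$ contains a point $(f_b(\theta)+2\delta,\theta)$ with $\delta>0$, the upper hyperplanes satisfy $f_\xi\geq\tau\geq\tau_b+\delta$. The connected set $\{f_b<t<\tau_b+\delta\}$ therefore lies in all the half-spaces. It meets $U$, and it is thick.
\end{proof}

\subsection{Cells}
Fix $p\in\M$, an index $i$, and a set $J$ of indices other than $i$. Put $q_j=D_j(p)$. For each $j\in J$, suppose given a family of timelike geodesic segments of $X_j$, of one of the following three kinds.
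\begin{itemize}
\item[(S)] A single segment starting at $q_j$.
\item[(P)] For $j\neq m$: all the segments from $z^{-N}q_j$ to $z^Nq_j$, for a given $N\geq1$. The points $z^rq_j$, $|r|\leq N$, are called \emph{marked}.
\item[(F)] For $j=m$: all the timelike segments $[q_m,q_m+v]$ with $v$ in a given non-zero class modulo $e^\perp$, where $e$ is a lightlike vector. The point $q_m$ is \emph{marked}. We allow this kind only if $\Omega_m(p')$ is invariant under translations by $e^\perp$ for every $p'\in L_{\{i\}\cup J\setminus\{m\}}(p)$.
\end{itemize}
Let $E_j$ be the union of the segments of the $j$-th family, and put $E=\prod_{j\in J} E_j$. A \emph{box} is a product $K=\prod_{j\in J}K_j$ of one segment from each family.

\begin{defi}
A point $x\in L_i(p)$ is \emph{free} if a box $K$ lifts to $L_J(x)$, with $(q_j)_{j\in J}$ lifting to $x$. A \emph{cell} is a connected component of the open set of free points. We identify it with its image in $X_i$.
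\end{defi}

Freeness does not depend on the box. Indeed, Corollary \ref{transport} extends a lift from $K$ to $E$ one factor at a time, by causal convexity for kind (P) and by $e^\perp$-invariance for kind (F). For a cell $U$ we obtain in this way a lift $s$ of $U\times E$.

For $k\in E$, the set $s(U\times\{k\})$ lies in one leaf of $\F_i$. We denote by $\Omega(k)$ the image of this leaf. By Corollary \ref{transport},
\begin{equation}\label{cell}
U\text{ is a component of the open set }\bigcap_{k\in K}\Omega(k).
\end{equation}
We call $U$ \emph{regular} if $\Omega(k)=X_i$ whenever some coordinate of $k\in E$ is a marked point. When $J$ is empty, the only cell is the leaf itself, and it is regular.

\subsection{Quadratic forms attached to a cell}
In the rest of this section, $X_i$ is anti de Sitter of dimension $n$. Let $\mathcal Q$ be the set of quadratic forms on $\R^{2,n-1}$ which are not multiples of $\langle\cdot,\cdot\rangle$, taken up to scale.

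\begin{pr}\label{marking}
One can attach to each regular cell $U\neq X_i$ a probability measure $\mu_U$ on $\mathcal Q$, in a measurable and $\Gamma$-equivariant way. This measure depends only on $U$ and on the families of segments.
\end{pr}

If $U$ is not bounded in the future, we reverse time. So we may assume that some $\Omega(k)$ has a future boundary.

A \emph{label} in the factor $j$ is a number in $[0,1]$ for kinds (S) and (F), and a hyperplane meeting the segments for kind (P). A label determines a point on each segment of the family, namely the point with this affine parameter, or the intersection point. A tuple of labels $\lambda=(\lambda_j)_{j\in J}$ thus determines a point $k_K(\lambda)$ in each box $K$, and this point depends continuously on $\lambda$.

By \eqref{cell}, the future boundary of $U$ is the graph of a Lipschitz function, which is an infimum of functions $f_\xi$. Let $x\in X_i$ be a point of this boundary at which the function is differentiable. The set
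\[B=\{k\in E:x\notin\Omega(k)\}\]
is closed and non-empty. For $k\in B$, the future boundary of $\Omega(k)$ is tangent to the graph at $x$. It is therefore a hyperplane $H(\xi_x)$ that does not depend on $k$.

\begin{claim}\label{labels}
There is $\lambda$ such that $k_K(\lambda)\in B$ for every box $K$.
\end{claim}

\begin{proof}
We prove the corresponding statement for every non-empty slice $B'$ of $B$ obtained by fixing some of the coordinates. We argue by induction on the number of remaining coordinates. Let $j$ be one of them, and write the points of the slice as $(y,w)$ with $y\in E_j$. Let $Z$ be the projection of $B'$ to $E_j$. By induction, each $y\in Z$ is the projection of a point $(y,w)\in B'$ with $w$ in a fixed compact box. So $Z$ is closed in $E_j$.

It suffices to find $y_0\in Z$ and a label $\lambda_j$ such that $(y_0,w)\in B'$ implies $(y,w)\in B'$ for all the points $y$ determined by $\lambda_j$. One then applies the induction hypothesis to the slice at $y_0$. For kind (S), any $y_0\in Z$ will do.

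For the other two kinds, let $a$ be the common initial point of the segments. It is marked, so $x\in\Omega(a,w)$ for all $w$. Let $\Theta(w)\subset X_j$ be the image of the $\F_j$-leaf through the corresponding point over $(x,a,w)$. We have the following property.
\begin{itemize}
\item[$(**)$] On each segment, the first point $y$ with $(y,w)\in B'$ is the first point outside $\Theta(w)$.
\end{itemize}
Indeed, if $[a,y]\times\{w\}$ avoids $B'$, then the points over $x$ in the corresponding $\F_i$-leaves form a lift of $[a,y]$, by Corollary \ref{transport}. So $[a,y]\subset\Theta(w)$. Conversely, a lift of $[a,y]$ over $x$ extends over a neighbourhood of $x$. It agrees with $s$ over the points of $U$, so $[a,y]\times\{w\}$ avoids $B'$. In particular, $(E_j\cap\partial\Theta(w))\times\{w\}\subset B'$.

For kind (F), the domains $\Theta(w)$ are $e^\perp$-invariant. All the segments thus leave a given $\Theta(w)$ at the same parameter, if they leave it at all. Let $\lambda_j$ be the infimum of these parameters, and $y_0$ a point with parameter $\lambda_j$. Then $y_0\in Z$. If $(y_0,w)\in B'$, the exit parameter of $\Theta(w)$ equals $\lambda_j$, and $(**)$ gives what we want.

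For kind (P), choose the conformal model of $X_j$ so that one of the segments is vertical. Let $g$ be the infimum of the functions whose graphs are the future boundaries of the $\Theta(w)$. The graph of $g$ meets the vertical segment at a point of $Z$. By regularity this point is not marked, so it is interior to $E_j$. Choose a nearby point $y_0$ of the graph at which $g$ is differentiable. It is a limit of points of the sets $E_j\cap\partial\Theta(w)$, so it belongs to $Z$. If $(y_0,w)\in B'$, then $y_0\notin\Theta(w)$, and the future boundary of $\Theta(w)$ is the hyperplane tangent to the graph at $y_0$. We take this hyperplane as $\lambda_j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{marking}]
Let $\mathcal O$ be the set of pairs $(\xi,\lambda)$, with $\xi\in\partial X_i$, such that:
\begin{enumerate}
\item the closures in $\overline X_i$ of $U$ and of $\{t>f_\xi\}$ meet;
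\item $\Omega(k_K(\lambda))\subset\{t<f_\xi\}$ for every box $K$.
\end{enumerate}
This definition involves no choice. By Claim \ref{labels}, $\mathcal O$ contains a pair $(\xi_x,\lambda)$. Both conditions are closed, the second by Corollary \ref{transport}. The first bounds the time of $\xi$ from above and the second bounds it from below. Hence $\mathcal O$ is compact.

\emph{A random label.} By regularity, no hyperplane occurring as a label in $\mathcal O$ contains a marked point. We encode such a hyperplane by a pair $(r,\eta)$, where it passes between $z^rq_j$ and $z^{r+1}q_j$, and $\eta$ is its null vector normalized by $\langle\eta,q_j\rangle=-1$. The tuples $\lambda$ occurring in $\mathcal O$ then form a compact subset $C$ of a vector space on which $G$ acts linearly.

Choose a linear form on the span of $C$ at random, uniformly in the convex body $\{\varphi:|\varphi|\leq1\text{ on }C\}$. The support function of $C$ is differentiable almost everywhere, so almost every $\varphi$ attains its maximum on $C$ at a single point $\lambda$. It remains to attach a form $P\in\mathcal Q$ to $\lambda$; the measure $\mu_U$ will be the law of $P$.

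\emph{The form.} The set $\Lambda=\{\xi:(\xi,\lambda)\in\mathcal O\}$ is compact and non-empty. Let $W\subset\R^{2,n-1}$ be spanned by the vectors $\hat\xi$ with $\xi\in\Lambda$. We show that $W$ is a proper subspace. Pick a box $K$, and let $H(\xi_0)$ be the future boundary of $\Omega(k_K(\lambda))$. For $\xi\in\Lambda$, condition (2) gives $\tau-\tau_0\geq d(u,u_0)$. If this inequality were strict, then $f_\xi-f_{\xi_0}$ would have a positive lower bound. This would contradict (1), since $U$ lies below $H(\xi_0)$. So $W\subset\hat\xi_0^\perp$ by \eqref{pairing}.

If $W$ is non-degenerate, put $P(v)=\langle v_W,v_W\rangle$, where $v_W$ is the orthogonal projection to $W$. If the radical of $W$ is a line $\R\eta$, put $P(v)=\langle v,\eta\rangle^2$. If the radical is a plane, it contains every null vector orthogonal to it, so it equals $W$. Then $\Lambda$ is totally ordered by \eqref{pairing}, and we put $P(v)=\langle v,\hat\xi\rangle^2$ for its least element $\xi$. In each case $P$ is non-zero and degenerate, so it defines an element of $\mathcal Q$.

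The construction is equivariant. As for measurability, the boundary hyperplanes of the leaves are Borel functions by Corollary \ref{transport}, and (2) can be tested on a countable dense set of boxes. So $\mathcal O$ is a section of a Borel set with compact sections. It is therefore a Borel function of the data \cite[Theorem 28.8]{Ke}, and so is $\mu_U$.
\end{proof}

\subsection{Thick cells are negligible}
We now let the families of segments depend on a parameter. Consider a $\Gamma$-invariant Borel union of leaves of $\F_i$. Suppose that each of these leaves is given, measurably and equivariantly, a $\sigma$-finite measure space of parameters $\nu$, and that each $\nu$ determines families of segments as above. The set of pairs $(p,\nu)$ carries the measure $d\vol(p)\,d\nu$.

Suppose also that we are given countably many invariant Borel sets $Z_a$ of pairs, each of finite measure modulo $\Gamma$. We call a cell $U$ for the parameter $\nu$ \emph{tame} if, for every subset $R\subset U$ on which $t$ is bounded, $R\times\{\nu\}$ is contained in a single $Z_a$.

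\begin{pr}\label{key}
The set of pairs $(p,\nu)$ such that $p$ lies in a cell $U\neq X_i$ which is regular, tame and thick has measure zero.
\end{pr}

\begin{proof}
For $P\in\mathcal Q$, viewed as a function on $X_i$, let $\phi^P$ be the local flow of $\grad\log|P|$. In the conformal model, $P=\rho^{-2}F$ with $F$ smooth on $\overline X_i$. Denoting by $\nabla$ the gradient for $-dt^2+d\theta^2$, we have
\[\grad\log|P|=-2\rho\nabla\rho+\rho^2\nabla F/F.\]
Near a boundary point where $F\neq0$, this field has size $O(\rho)$ and divergence $2(n-1)+O(\rho)$, and its orbits satisfy $\dot\rho=-2\rho+O(\rho^2)$. Orbits that start close enough to such a point therefore stay close to it for all positive times. These boundary points are dense, because $P$ is not a multiple of $\langle\cdot,\cdot\rangle$.

Consider the triples $(p,\nu,P)$ such that $p$ lies in a regular cell $U\neq X_i$, with the measure $d\vol(p)\,d\nu\,d\mu_U(P)$. Let $T_a$ be the set of triples for which the forward $\phi^P$-orbit of $p$ is defined for all times, and stays in $U$, in $\{x:(x,\nu)\in Z_a\}$, and in the region where the divergence is at least $1$.

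The set $T_a$ has finite measure modulo $\Gamma$. The map $(p,\nu,P)\mapsto(\phi^P_1(p),\nu,P)$ is an equivariant injection of $T_a$ into itself. It preserves the cell, hence also $\mu_U$, and its leafwise Jacobian is at least $\exp(1)$. By (V2), $T_a$ is null.

On the other hand, let $U$ be a cell as in the statement. By the first paragraph, for every $P$ there is a non-empty open set of points $p\in U$ with $(p,\nu,P)\in\bigcup_aT_a$. Hence the null set
\[\Big\{(p,\nu):\ \mu_U\big\{P:(p,\nu,P)\in\textstyle\bigcup_aT_a\big\}>0\Big\}\]
meets $U\times\{\nu\}$ in a set of positive leafwise volume. We conclude by (V1).
\end{proof}

With $J$ empty and no parameter, this gives the following.

\begin{cor}\label{single}
If $X_i$ is anti de Sitter, then $\Omega_i(p)=X_i$ for almost every $p$.
\end{cor}

\section{The case of several Lorentz factors}

\begin{pr}\label{product}
Let $I\subset\{1,\dots,\ell\}$ and $A=I\setminus\{m\}$. For almost every $p$, the leaf $L_I(p)$ develops bijectively onto $X_A\times\Omega_m(p)$ if $m\in I$, and onto $X_A$ otherwise.
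\end{pr}

The proof, by induction on $|I|$, occupies this section. The case $|I|=1$ is given by Proposition \ref{leaves} and Corollary \ref{single}. Let $|I|\geq2$, and assume the result for all proper subsets of $I$. We write the proof for $m\in I$. If $m\notin I$, everything that concerns $X_m$ is to be omitted.

Where $\Omega_j(p)=X_j$, the map $z$ of an anti de Sitter factor $X_j$ lifts to a volume-preserving map $z_j$ along the leaves. Call $p$ \emph{generic} if the proposition holds, for all proper subsets of $I$, at all the points $z_j^rp$ with $j\in A$ and $r\in\Z$. Almost every point is generic.

For a generic $p$ and a timelike vector $v_m$ of $X_m$, we call the pair $(p,v_m)$ \emph{obstructed} if
\[[q_m,q_m+v_m]\subset\Omega_m(p)\quad\text{and}\quad X_A\times[q_m,q_m+v_m]\text{ has no lift through }p.\]
(If $m\notin I$, this just says that $X_A$ has no lift through $p$.) The main point is to show that almost no $p$ belongs to an obstructed pair.

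\subsection{The parameters}
For $j\in A$, let $\V_j$ be the set of timelike vectors at $q_j$, with Lebesgue measure. A vector $v_j$ determines the segment $\exp([0,1]v_j)$, of kind (S).

For the flat factor, suppose that $L_A(p)$ develops bijectively onto $X_A$. Consider all the boundary hyperplanes of the domains $\Omega_m(p')$ with $p'\in L_A(p)$. If there are none, then there is no obstructed pair on this leaf, and we discard it. Two cases remain.
\begin{itemize}
\item If these hyperplanes are not all parallel, we define $\V_m$ in the same way as the other $\V_j$.
\item If they are all parallel to $e^\perp$, we let $\V_m$ be the set of non-zero classes modulo $e^\perp$. This is a punctured line, and we give it the measure $dx/|x|$. A class determines a family of kind (F), and being obstructed depends only on the class. We call this the \emph{parallel case}.
\end{itemize}
The measure space $\V_m$ is equivariant and constant along $L_A(p)$.

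\subsection{Transverse bounds}
For $j\in I$ and $N\geq1$, let $\Delta_j(p,N)\subset X_j$ be the cell of $p$ in $L_j(p)$ for the following families: kind (P) with the integer $N$ in the factors of $A\setminus\{j\}$, and, if $j\neq m$, the family given by $v_m\in\V_m$. We omit $v_m$ from the notation.

Suppose that $(p,v_m)$ is obstructed. By genericity, $\Delta_j(p',N)$ is defined for every $p'\in L_{A\setminus\{j\}}(p)$. Lifts extend from segments to diamonds, by causal convexity and Corollary \ref{transport}. So, for any two points $p',p''$ of this leaf,
\begin{equation}\label{monotone}
\Delta_j(p'',N'')\subset\Delta_j(p',N')\quad\text{if}\quad (N''-N'-1)\pi\geq\max_{h\in A\setminus\{j\}}|t_h(p'')-t_h(p')|,
\end{equation}
where $t_h$ is the time coordinate in $X_h$.

Let $V_j(p,N)$ be the convex hull of the lightlike vectors $w$ at $q_j$ such that $\exp([-1,1]w)\subset\Delta_j(p,N)$. It is a neighbourhood of $0$. If it is unbounded, then $\Delta_j(p,N)$ contains a complete lightlike geodesic through $q_j$. Indeed, there is such a geodesic in the closure, and it cannot meet a boundary hyperplane without crossing it. In the parallel case, we define $V_m(p,N)$ instead as the largest symmetric interval contained in the image of $\Delta_m(p,N)-q_m$ modulo $e^\perp$.

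For $N,b\geq1$, consider the following condition on $p$ and $v_j\in\V_j$:
\begin{equation}\label{finite}
\vol V_j(p,N)\leq b\quad\text{and}\quad v_j\in bV_j(p,N).
\end{equation}
For $j=m$ in the parallel case, we replace it by the requirement that $V_m(p,N)$ be bounded and that $v_m\in bV_m(p,N)\setminus b^{-1}V_m(p,N)$. In all cases, the set of $v_j$ satisfying the condition has measure bounded in terms of $b$. Moreover, \eqref{monotone} gives the following property.
\begin{itemize}
\item[(T)] Assume that $V_j(p,N_0)$ is bounded for some $N_0$. Let $v_j\in\V_j$, and let $R\subset L_{A\setminus\{j\}}(p)$ be bounded in time. Then for every large $N$, and for every $b$ large enough in terms of $N$, condition \eqref{finite} holds at all points of $R$.
\end{itemize}
Indeed, for large $N$ there is $N_1$ such that $V_j(p,N_1)\subset V_j(p',N)\subset V_j(p,N_0)$ for all $p'\in R$.

\begin{lemma}\label{bounded}
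For almost every obstructed pair $(p,v_m)$ and every $j\in I$, the set $V_j(p,N)$ is bounded for large $N$.
\end{lemma}

\begin{proof}
For each $p'\in L_A(p)$, we have $\Delta_m(p,N)\subset\Omega_m(p')$ when $N$ is large. This proves the assertion for $j=m$ in the parallel case. In the other case, it suffices to add that a lightlike line cannot avoid two non-parallel hyperplanes. So the assertion for $j=m$ holds for every obstructed pair.

Let $j\in A$. If $\Delta_j(p,N)=X_j$ for arbitrarily large $N$, then extending the lifts to diamonds gives a lift of $X_A\times[q_m,q_m+v_m]$. So $\Delta_j(p,N)\neq X_j$ for large $N$.

This cell is regular. Indeed, if the coordinate $k_h$ is marked, then $\Omega(k)$ is the image of an $\F_j$-leaf contained in some $L_{I\setminus\{h\}}(z_h^rp)$, or in $L_A(p)$ if $h=m$. It equals $X_j$ because $p$ is generic.

By (T), the cell is also tame, for the parameter $v_m$ and the sets defined by condition \eqref{finite} in the factor $m$. Proposition \ref{key} shows that, for almost every pair, it is not thick. By Lemma \ref{nullline}, it contains no complete lightlike geodesic.
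\end{proof}

\subsection{Obstructed pairs}

\begin{lemma}\label{unobstructed}
Almost no $p$ belongs to an obstructed pair.
\end{lemma}

\begin{proof}
Fix $i\in A$, put $J=I\setminus\{i\}$, and take parameters $\nu=(v_j)\in\prod_{j\in J}\V_j$. Say that $\nu$ is \emph{blocked} if some point of $L_i(p)$ is not free for $\nu$. For $\sigma\in[0,1]^J$, put $\sigma\nu=(\sigma_jv_j)$, and let
\[\Sigma(\nu)=\{\sigma\in[0,1]^J:\sigma\nu\text{ is blocked}\}.\]
Here segments are allowed to be points. When $\Sigma(\nu)$ is a non-empty compact subset of $(0,1]^J$, we let $\sigma^*$ be its lexicographic minimum and put $\nu^*=\sigma^*\nu$. Otherwise we put $\nu^*=\nu$. Note that $\nu^*$ depends only on $\nu$ and on the leaf $L_i(p)$.

We apply Proposition \ref{key} twice, with the same parameter $\nu$: once to the families given by $\nu$, and once to those given by $\nu^*$. The sets $Z_a$ are indexed by $a=(N,b)$, and are defined by imposing \eqref{finite} for all $j\in J$. They have finite measure modulo $\Gamma$, as one sees by integrating in $v_m$ last. The cell of a generic $p$ is regular, since the only possible marked point is $q_m$. It is tame when $(p,v_m)$ satisfies the conclusion of Lemma \ref{bounded}, by (T). Finally, if $p$ is generic and free for a blocked $\nu$, then $(p,v_m)$ is obstructed. We conclude that almost every $p$ is generic and has the following property.
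\begin{itemize}
\item[(N)] For almost every blocked $\nu$ for which $p$ is free, neither the cell of $p$ for $\nu$ nor the cell of $p$ for $\nu^*$ is a thick proper subset of $X_i$.
\end{itemize}

Suppose that such a point $p$ belongs to an obstructed pair. Then $\Delta_i(p,N)\neq X_i$ for some $N$. Cut the segments of kind (P) at the points $q_j$. This divides a box into finitely many smaller ones, and a point that is free for all of them is free for the whole box. So there is a blocked $\nu$ for which $p$ is free.

We also note that if a compact subset of $L_i(p)$ is free for one blocked $\nu$, then it is free for a non-empty open set of blocked parameters. To see this, move the endpoint of each segment slightly, in any timelike direction pointing away from $q_j$. The compact set stays free. The parameter stays blocked, by causal convexity.

Let $c\subset L_i(p)$ be a timelike geodesic segment from $z_i^{-2}p$ to $z_i^2p$. If $c$ is free, then the cell of $p$ contains a slab, by \eqref{cell} and causal convexity, so it is thick. By (N) and the previous paragraph, $c$ is free for no blocked parameter.

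Now take any blocked $\nu$ for which $p$ is free. Since $p$ is generic, $\sigma\nu$ is not blocked when some $\sigma_j$ vanishes. Hence
\[\Sigma(\nu)=\{\sigma:c\text{ is not free for }\sigma\nu\},\]
and this is a non-empty compact subset of $(0,1]^J$. Let $K$ be a box for $\nu^*$, and let $k^*$ be its corner opposite to $(q_j)_{j\in J}$. Every other point $k\in K$ lies in a box for some $\sigma\nu$ with $\sigma$ lexicographically smaller than $\sigma^*$. Such a parameter is not blocked, so $\Omega(k)=X_i$.

By \eqref{cell}, the cell of $p$ for $\nu^*$ is therefore $\Omega(k^*)$, which is thick. It is not $X_i$, because $\nu^*$ is blocked. This holds for a non-empty open set of $\nu$, which contradicts (N).
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{product}]
If $m\notin I$, then Lemma \ref{unobstructed} gives a lift of $X_A$ through almost every $p$. Its image is open and closed in $L_I(p)$, and we are done.

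Let $m\in I$, and let $p$ be generic and in no obstructed pair. For $p'\in L_A(p)$, the domain $\Omega_m(p')$ contains every timelike segment of $\Omega_m(p)$ that starts at $q_m$.

Any hyperplane $H$ that meets $\Omega_m(p)$ meets one of these segments. This is clear if $\Omega_m(p)=X_m$, or if $H$ is parallel to its boundary. Otherwise $H$ crosses the lightlike line through $q_m$ parallel to that boundary, and hence it crosses nearby timelike lines inside $\Omega_m(p)$. It follows that $\Omega_m(p)\subset\Omega_m(p')$.

By (V1), for almost every $p$ the opposite inclusion holds for almost every $p'\in L_A(p)$. It then holds for every $p'$, by the openness in Corollary \ref{transport}. So $\Omega_m$ is constant on $L_A(p)$, and $X_A\times\Omega_m(p)$ lifts. The image of this lift is a union of leaves of $\F_A$ and also a union of leaves of $\F_m$. It is thus all of $L_I(p)$.
\end{proof}

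\section{The flat factor}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{product} to $I=\{1,\dots,\ell\}$, and then Lemma \ref{Yleaves}. If no $X_i$ is flat, this shows that $D$ is bijective. Otherwise $D$ is a diffeomorphism onto $X_A\times\Omega_m\times Y$, where $\Omega_m\subset X_m$ is as in Proposition \ref{leaves}.

Suppose that $\Omega_m\neq X_m$. The holonomy preserves $\Omega_m$ and the time orientation, so it preserves a boundary hyperplane $H$. We use the cohomological idea of Goldman and Hirsch \cite{GH} in the factor $X_m$ alone.

Since $H$ is an affine space, a partition of unity on $M$ gives a smooth equivariant map $f:\M\to H$. The straight-line homotopy from $f$ to $D_m$ is equivariant. Hence $D_m^*\vol_{X_m}$ and $f^*\vol_{X_m}$ descend to cohomologous forms on $M$. The second form vanishes, because $\dim H<\dim X_m$. The volume form of $M$ is the wedge product of the first form with a closed form, so it is exact. This is impossible on a compact manifold without boundary.

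Therefore $\Omega_m=X_m$, the developing map is an isometry onto $X$, and $M$ is geodesically complete.
\end{proof}

\begin{thebibliography}{DGH2}

\bibitem[AH]{AH} S. Allout and M. Hanounah, \emph{Completeness of compact locally symmetric Lorentz manifolds}, arXiv:2503.07843.

\bibitem[CW]{CW} M. Cahen and N. Wallach, \emph{Lorentzian symmetric spaces}, Bull. Amer. Math. Soc. 76 (1970), 585--591.

\bibitem[CM]{CM} E. Calabi and L. Markus, \emph{Relativistic space forms}, Ann. of Math. 75 (1962), 63--76.

\bibitem[Ca]{Ca} Y. Carri\`ere, \emph{Autour de la conjecture de L. Markus sur les vari\'et\'es affines}, Invent. Math. 95 (1989), 615--628.

\bibitem[DGH1]{DGH1} F. Diaf, B. Galiay and M. Hanounah, \emph{Completeness of closed Kleinian flat pseudo-Riemannian manifolds of signature $(2,2)$}, arXiv:2601.01276.

\bibitem[DGH2]{DGH2} F. Diaf, B. Galiay and M. Hanounah, \emph{On divisible domains of the flat affine space with parallel volume}, arXiv:2611.19331.

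\bibitem[Fr]{Fr} C. Frances, \emph{Isometry group of Lorentz manifolds: a coarse perspective}, arXiv:2102.09213.

\bibitem[GH]{GH} W. Goldman and M. W. Hirsch, \emph{The radiance obstruction and parallel forms on affine manifolds}, Trans. Amer. Math. Soc. 286 (1984), 629--649.

\bibitem[Ha]{Ha} M. Hanounah, \emph{On completeness of certain locally symmetric pseudo-Riemannian manifolds of signature $(2,2)$}, arXiv:2506.13924.

\bibitem[HM]{HM} M. Hanounah and L. Mehidi, \emph{On completeness of foliated structures, and null Killing fields}, arXiv:2403.15722.

\bibitem[Ke]{Ke} A. S. Kechris, \emph{Classical descriptive set theory}, Graduate Texts in Mathematics 156, Springer, 1995.

\bibitem[Kl]{Kl} B. Klingler, \emph{Compl\'etude des vari\'et\'es lorentziennes \`a courbure constante}, Math. Ann. 306 (1996), 353--370.

\bibitem[LM]{LM} T. Leistner and T. Munn, \emph{Completeness of certain compact Lorentzian locally symmetric spaces}, C. R. Math. Acad. Sci. Paris 361 (2023).

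\bibitem[LS]{LS} T. Leistner and D. Schliebner, \emph{Completeness of compact Lorentzian manifolds with abelian holonomy}, Math. Ann. (2016).

\bibitem[MZ]{MZ} L. Mehidi and A. Zeghib, \emph{On completeness and dynamics of compact Brinkmann spacetimes}, arXiv preprint, 2022.

\bibitem[Th]{Th} N. Tholozan, \emph{Sur la compl\'etude de certaines vari\'et\'es pseudo-riemanniennes localement sym\'etriques}, Ann. Inst. Fourier 65 (2015); arXiv:1307.3315.

\bibitem[Wu]{Wu} H. Wu, \emph{On the de Rham decomposition theorem}, Illinois J. Math. 8 (1964), 291--311.

\bibitem[Ze]{Ze} A. Zeghib, \emph{Isometry groups and geodesic foliations of Lorentz manifolds. Part II: Geometry of analytic Lorentz manifolds with large isometry groups}, Geom. Funct. Anal. 9 (1999), 823--854.

\end{thebibliography}

\end{document}
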